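\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\phim}[1]{\phi^{\mathrm{mon}}_{#1}}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\HO}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

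\title[Purity for finite-dimensional Jacobi algebras]{Purity and positivity for finite-dimensional Jacobi algebras of arbitrary quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the BPS cohomology of every finite-dimensional Jacobi algebra is pure, with no assumption on the quiver or the potential, and for every generic stability parameter. It is built from tensor products of vanishing cohomologies of simple singularities, and at attractor parameters it is a direct sum of them. We also bound the attractor invariants sharply in terms of the dimension of the algebra. These results extend and strengthen Davison's positivity theorem for symmetric quivers. An example shows that the Hodge structures need not be of Tate type, even for a generic potential on a quiver without loops or 2-cycles.
\end{abstract}

\maketitle

\section{Introduction}
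\subsection{Purity of BPS cohomology}
Let $A$ be a finite-dimensional Jacobi algebra, algebraic or analytic, of a quiver $Q$ with potential $W$. For a dimension vector $\gamma$ and a generic stability parameter $\theta$, Davison and Meinhardt \cite{DM} define the BPS cohomology $\BPS^\theta_{A,\gamma}$. This is a cohomologically graded monodromic mixed Hodge structure. Its Euler characteristic and its weight polynomial are the numerical and refined BPS invariants of $A$.

If $Q$ is symmetric, then $\theta$ can be dropped. In this case Davison \cite[Thm.B, Thm.3.8]{D1} proved that $\BPS_{A,\gamma}$ is self-dual and lies in degree zero, and that its dimension $\omega_\gamma$ satisfies
\begin{equation}\label{old}
\dim(A)\geq\sum_\gamma|\gamma|^2\omega_\gamma,
\end{equation}
with equality for analytic $A$. He proved purity when $W$ is also quasi-homogeneous, and conjectured it for contraction algebras of flopping curves \cite[Cor.3.10, Conj.5.8]{D1}. We remove the hypotheses on both $Q$ and $W$, and describe the Hodge structures that occur.

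For an isolated hypersurface singularity $f$, let $V(f)$ be the stalk of $\phim{f}\IC_{\mathbb{A}^n}$ at the singular point. A finite direct sum of objects $V(f)$, with each $f$ a simple (ADE) singularity, will be called \emph{of simple type}. Such an object lies in degree zero, is self-dual, and is pure of weight zero.

\begin{thmx}\label{ThmA}
Let $A$ be a finite-dimensional algebraic or analytic Jacobi algebra of an arbitrary quiver. For every $\gamma$ and every generic $\theta$, the BPS cohomology $\BPS^\theta_{A,\gamma}$ is pure. More precisely, it is a direct summand of a finite direct sum of objects
\begin{equation}\label{blocks}
V(f_1)\otimes\cdots\otimes V(f_n)\otimes\LL^{j/2},\qquad f_1,\dots,f_n\text{ simple singularities},\quad j\in\ZZ.
\end{equation}
In particular, every refined BPS invariant of $A$ lies in $\mathbb{N}[(-q^{1/2})^{\pm1}]$. The cohomological Hall algebra of $A$ is also pure.
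\end{thmx}

The case of contraction algebras is \cite[Conj.5.8]{D1}. Purity does not follow from self-duality and concentration in degree zero: $V(x^3+x^2y^2+y^7)$ has both properties and is impure.

\subsection{Positivity of attractor invariants}
For non-symmetric quivers, \eqref{old} needs to be reformulated. The Kronecker quiver has a stability condition with infinitely many nonzero BPS invariants, one of them equal to $-2$. The remedy is to let $\theta$ depend on $\gamma$.

Write $\langle-,-\rangle$ for the antisymmetrised Euler form. An \emph{attractor parameter} for $\gamma$ is a generic perturbation of $\langle-,\gamma\rangle$; see \S\ref{conv}. The resulting invariants determine all the others by wall crossing \cite{KS,MP}. For symmetric quivers they are the invariants in \eqref{old}.

\begin{thmx}\label{ThmB}
Let $A$ be as in Theorem \ref{ThmA}, and let $\theta$ be an attractor parameter for $\gamma$. Then $\BPS^\theta_{A,\gamma}$ is of simple type. Its dimension $\omega_\gamma$ is independent of $\theta$, and
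\begin{equation}\label{new}
\dim(A)\geq\sum_\gamma|\gamma|^2\omega_\gamma+\sum_{\gamma,\delta}\max(\langle\gamma,\delta\rangle,0)\,|\gamma|\,|\delta|\,\omega_\gamma\omega_\delta .
\end{equation}
If $A$ is analytic, then $\dim(A)=\sum_\gamma|\gamma|^2\omega_\gamma$ if and only if $Q$ is symmetric.
\end{thmx}

The bound \eqref{new} is attained by analytic Jacobi algebras of symmetric quivers, by all generalised Kronecker quivers, and by the oriented triangle with its cubic potential. It comes from an exact formula, \eqref{exact} below, which recovers the dimension of an analytic $A$ from the $\omega_\gamma$ and the form $\langle-,-\rangle$.

\subsection{Monodromy for generic potentials}
On a symmetric quiver, nontrivial monodromy is a feature of special potentials. One might therefore hope that for generic potentials only the powers $\LL^{j/2}$ are needed in \eqref{blocks}. This is false.

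\begin{thmx}\label{ThmC}
There is a quiver with nine vertices and no loops or 2-cycles, together with thirteen cycles in it, with the following property. For every analytic potential in which these cycles all occur, the Jacobi algebra is finite-dimensional, and $V(x^3)$ is a direct summand of one of its BPS cohomologies.
\end{thmx}

\subsection{Related work}
Purity for quasi-homogeneous potentials comes from \cite{DMSS}. It was proved for the moduli spaces attached to cluster monomials in \cite{D2}, and for a family of length two flops by van Garderen \cite{vG}. On the non-symmetric side, Mou \cite{Mou} and Qin \cite{Qin} identified stability scattering diagrams with cluster scattering diagrams in the presence of a reddening sequence. Once-punctured surfaces are treated in \cite{CMQ}, and low degree BPS cohomology of the Markov quiver in \cite{D3}.

Our proof reduces to quivers with one vertex, where it uses normal forms for potentials in two variables. Such normal forms are the subject of work of Brown and Wemyss \cite{BW1,BW2} and Bi \cite{Bi}. We claim no priority for the classification, but we prove the version that we need. Potentials of the shape used in \S\ref{nfsec} go back to \cite{CKV}, and the count in \S\ref{countsec} is modelled on \cite{BKL}.

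\subsection{Plan of the paper}
Section \ref{DTsec} collects background. In Section \ref{attsec} we express attractor cohomology through finite-dimensional Jacobi algebras with one vertex. In Section \ref{onesec} we show that their BPS cohomology is of simple type. For this we deform the potential so that the algebra breaks up while the cohomology in one chosen dimension is unchanged. Section \ref{finalsec} proves the three theorems.

\section{Cohomological Donaldson--Thomas theory}\label{DTsec}
\subsection{Conventions}\label{conv}
We follow \cite[Sec.2]{D1} for monodromic mixed Hodge modules. Thus $\IC$ is normalised to be self-dual, and $\LL^{1/2}$ sits in cohomological degree one. A graded object is pure if its $j$th cohomology is pure of weight $j$. We put
\[
|\gamma|=\sum_i\gamma_i,\qquad\chi(\alpha,\beta)=\sum_i\alpha_i\beta_i-\sum_{a\in Q_1}\alpha_{s(a)}\beta_{t(a)},\qquad\langle\alpha,\beta\rangle=\chi(\alpha,\beta)-\chi(\beta,\alpha).
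\]
We apply these forms to modules through their dimension vectors. Modules are finite-dimensional, and $\hom$ and $\ext$ denote dimensions.

Analytic potentials are assumed to have no terms of length less than two. An analytic potential with finite-dimensional Jacobi algebra is related by an analytic change of variables to any analytic potential that agrees with it to sufficiently high order \cite[Thm.4.4]{HK}. We may therefore take $W$ to be a polynomial, so that an analytic $A$ is the completion of the algebraic Jacobi algebra $\CC(Q,W)$. For the same reason, formal changes of variables do not affect the invariants below.

As in \cite{D1}, let $\cS$ be the category of nilpotent $\CC(Q,W)$-modules in the analytic case. In the algebraic case, let it consist of the modules on whose composition factors $\Tr(W)$ vanishes. Then $\cS$ is closed under subquotients and extensions. It is the module category of a quotient $\bar A$ of $A$, with $\bar A=A$ in the analytic case. It defines an open and closed part of the critical locus of $\Tr(W)$ \cite[Prop.2.11, Prop.3.7]{D1}, and in the definitions below we restrict to this part.

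A homomorphism $\theta\colon\ZZ^{Q_0}\to\mathbb{R}$ defines slopes $\theta(\gamma)/|\gamma|$. A module is semistable if no submodule has larger slope. Let $\mathfrak{M}^\theta_\gamma$ be the stack of semistable $\CC Q$-modules of dimension $\gamma$, and $\Msp^\theta_\gamma$ its coarse space. We omit $\theta$ when it is zero. Call $\theta$ \emph{generic} for $\gamma$ if $\theta(\gamma)=0$ and $\langle-,-\rangle$ vanishes on $\ker\theta$. Set
\[
\HH^\theta_\gamma=\HO(\mathfrak{M}^\theta_\gamma,\phim{\Tr(W)}\IC),\qquad\BPS^\theta_{A,\gamma}=\HO(\Msp^\theta_\gamma,\phim{\Tr(W)}\IC').
\]
In the second definition $\theta$ is generic, and $\IC'$ is $\IC$ if stable $\CC Q$-modules exist and zero otherwise. The cohomological Hall algebra is $\bigoplus_\gamma\HH_\gamma$.

An \emph{attractor parameter} for $\gamma$ is a $\theta$ with $\ker\theta=\QQ\gamma\cap\ZZ^{Q_0}$, such that $\theta(\alpha)$ has the sign of $\langle\alpha,\gamma\rangle$ whenever $0\leq\alpha\leq\gamma$ and $\langle\alpha,\gamma\rangle\neq0$. It is then also an attractor parameter for the smaller dimension vectors proportional to $\gamma$.

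\subsection{Integrality and wall crossing}
\begin{theorem}[{\cite[Thm.A, Thm.B]{DM}}]\label{DMthm}
For every $\theta$ there is an isomorphism
\begin{equation}\label{WC}
\HH_\gamma\cong\bigoplus\HH^\theta_{\alpha_1}\otimes\cdots\otimes\HH^\theta_{\alpha_k}\otimes\LL^{-\sum_{i<j}\langle\alpha_i,\alpha_j\rangle/2},
\end{equation}
summed over decompositions $\gamma=\alpha_1+\dots+\alpha_k$ with strictly decreasing slopes. For generic $\theta$,
\begin{equation}\label{INT}
\bigoplus_{\theta(\gamma)=0}\HH^\theta_\gamma\cong\mathrm{Sym}\Bigl(\bigoplus_{\gamma\neq0,\ \theta(\gamma)=0}\ \bigoplus_{j\geq0}\BPS^\theta_{A,\gamma}\otimes\LL^{j+1/2}\Bigr).
\end{equation}
\end{theorem}

The sheaf version of \eqref{INT} shows that $\phim{\Tr(W)}\IC'$ is supported on polystable modules that satisfy the Jacobi relations. For symmetric $Q$ we have $\BPS^\theta_{A,\gamma}\cong\BPS_{A,\gamma}$ by \cite[Lem.4.10]{To}. Adding new loops at a vertex, with a nondegenerate quadratic potential in them, does not change $\HH_\gamma$, by the Thom--Sebastiani theorem. By \eqref{INT} it does not change the BPS cohomology of a symmetric quiver either.

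\subsection{Local quivers}
\begin{lemma}\label{local}
Let $W$ be any polynomial potential and let $\theta$ be generic. Let $N_1,\dots,N_k$ be pairwise non-isomorphic stable $\CC(Q,W)$-modules of slope zero. There is a symmetric quiver $Q'$ on $k$ vertices, with a polynomial potential $W'$ without constant or linear terms, such that:
\begin{enumerate}
\item the category of nilpotent $\CC(Q',W')$-modules is equivalent to that of $\CC(Q,W)$-modules which are iterated extensions of the $N_a$;
\item the analytic germ of $\Msp^\theta_\gamma(Q)$ at $\bigoplus N_a^{d_a}$ is isomorphic to that of $\Msp_d(Q')$ at $0$. The isomorphism identifies the two sheaves $\IC'$, and identifies $\Tr(W)$ with $\Tr(W')$ plus a constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Take as arrows $a\to b$ cocycles $\xi=(\xi_c)_{c\in Q_1}$ representing a basis of $\Ext^1_{\CC Q}(N_a,N_b)$. There are $\delta_{ab}-\chi(N_a,N_b)$ of them, so $Q'$ is symmetric. For a $\CC Q'$-module $M$ put $\Phi M=\bigoplus M_a\otimes N_a$, with $c\in Q_1$ acting by $1\otimes c+\sum_\xi\xi\otimes\xi_c$. Expanding $\Tr(W)(\Phi M)$ and dropping the constant defines $W'$.

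The exact functor $\Phi$ is bijective on $\Hom$ and $\Ext^1$ between vertex simples. Both path algebras are hereditary, so by induction on length this holds for all nilpotent modules. The differential of $\Tr(W)$ at a module is a linear form on its self-extensions over $\CC Q$, and it vanishes exactly when the Jacobi relations hold. This proves (1). In dimension $d$, the map $\Phi$ is a Luna slice at $\bigoplus N_a^{d_a}$, which near $0$ matches simple modules with stable ones \cite{ALB}. This proves (2).
\end{proof}

We call the completed Jacobi algebra $B$ of $(Q',W')$ the \emph{local algebra} at $N_1,\dots,N_k$. If it is finite-dimensional, the vanishing cycles of $\IC'$ at $\bigoplus N_a^{d_a}$ are $\BPS_{B,d}$.

\subsection{Families of functions}
Let $M$ be an irreducible affine variety, and let $f_t$ be a polynomial family of functions on $M$, with $t$ in a vector space $T$. Suppose that $o$ is an isolated point of the support of $\phim{f_0}\IC_M$. For small $t$ put
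\[
V_t=\bigoplus_p\bigl(\phim{f_t-f_t(p)}\IC_M\bigr)_p,
\]
where $p$ runs through a fixed Milnor ball around $o$.

\begin{lemma}\label{family}
\begin{enumerate}
\item For small $t$ we have $\dim V_t=\dim V_0$.
\item If $\dim T\geq\dim V_0$, and $V_t$ is of simple type for all small $t\neq0$, then $V_0$ is of simple type.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $M$ in affine space. The points contributing to $V_t$ are those where the graph of $df_t$ meets the characteristic cycle of $\IC_M$, and each contributes the intersection multiplicity \cite{Ma}. This gives (1).

These points form an algebraic cycle, which is finite of degree $n=\dim V_0$ over an \'etale neighbourhood of $0\in T$. Equality of the $n$ critical values is given by $n-1$ equations on this neighbourhood. Under the hypothesis of (2), they hold along a nonconstant map from a smooth algebraic curve through $0$. Let $D$ be a small disc in this curve. Subtract the common critical value, to get a function $F$ on $M\times D$ that vanishes on the critical cycle.

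Push forward $\IC_M\boxtimes\QQ_D$ from the product of the Milnor ball with $D$, along $(F,t)$. Since the characteristic variety is conic and isotropic, $\partial F/\partial t$ also vanishes on the critical cycle. So near the origin, the singular support of the direct image lies in the union of the zero section and the conormal bundle of $\{0\}\times D$. The direct image is therefore constant in the direction of $D$.

It follows that the finite pushforward to $D$ of $\phim{F}(\IC_M\boxtimes\QQ_D)$ is a variation of monodromic mixed Hodge structure, and that the base change morphisms identify its fibres with the $V_t$. The normalised spectral numbers of a simple singularity lie in $(-\frac12,\frac12)$. Hence for $t\neq0$ the monodromy of $V_t$ has finite order, and each eigenspace has a single Hodge type. These properties are constant in a variation, and they force the variation to be constant.
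\end{proof}

\section{BPS cohomology at attractor parameters}\label{attsec}
\subsection{Semistable modules}
For $\CC(Q,W)$-modules $M,N$ we have, as in \cite[Thm.7.6]{JS},
\begin{equation}\label{euler}
\langle M,N\rangle=\hom(M,N)-\ext^1(M,N)+\ext^1(N,M)-\hom(N,M).
\end{equation}
Indeed, the Hessian of $\Tr(W)$ at $M\oplus N$ pairs $\Ext^1_{\CC Q}(M,N)$ with $\Ext^1_{\CC Q}(N,M)$. Its two kernels are the extension groups over the Jacobi algebra, and they have the same codimension.

Let $\theta$ be an attractor parameter for $\gamma$. Replacing it by $\theta+c\langle-,\gamma\rangle$, for general $c\gg0$, does not change its sign on any $0\leq\alpha\leq\gamma$, so it does not change $\Msp^\theta_\gamma$. We may thus assume that
\begin{equation}\label{sign}
\theta(\alpha)<0\ \Longrightarrow\ \langle\alpha,\gamma\rangle\leq0\qquad\text{for all }\alpha\geq0\text{ with }|\alpha|\leq\dim(A).
\end{equation}
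Let $\mathcal{W}\subset\cS$ be the abelian category of semistable modules of slope zero.

\begin{proposition}\label{key}
There is an $X\in\mathcal{W}$ such that $\hom(X,N)\geq\dim N$ for all $N\in\mathcal{W}$. Consequently $\mathcal{W}$ contains finitely many stable modules, and the local algebra at any set of them is finite-dimensional.
\end{proposition}
\begin{proof}
Let $\bar A_{>0}\subset\bar A_{\geq0}$ be the parts of the Harder--Narasimhan filtration of the module $\bar A$ with positive and nonnegative slopes. Put $X=\bar A_{\geq0}/\bar A_{>0}$ and $F=\bar A/\bar A_{\geq0}$. For $N\in\mathcal{W}$ we have $\Hom(\bar A_{>0},N)=0=\Hom(N,F)$. Since $\bar A$ is projective in $\cS$, there is an exact sequence
\[
0\to\Hom(F,N)\to N\to\Hom(X,N)\to\Ext^1(F,N)\to0 .
\]
Together with \eqref{euler}, this gives
\[
\hom(X,N)=\dim N-\langle F,N\rangle+\ext^1(N,F).
\]
Either $F=0$ or $\theta(F)<0$, and the dimension vector of $N$ is a nonnegative multiple of $\gamma$. So $\langle F,N\rangle\leq0$ by \eqref{sign}, which proves the inequality.

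Every stable object of $\mathcal{W}$ is therefore a quotient of $X$, so there are finitely many. If $N$ has simple socle in $\mathcal{W}$, then $\hom(X,N)$ is at most the length of $X$. Thus the modules with simple socle over a local algebra $B$ have bounded dimension. Applying this to the indecomposable injectives of the algebras $B/\mathrm{rad}^nB$ shows that $B$ is finite-dimensional.
\end{proof}

\subsection{Reduction to one vertex}
\begin{corollary}\label{reduce}
If $\theta$ is an attractor parameter for $\gamma$, then $\BPS^\theta_{A,\gamma}$ is a finite direct sum of objects $\BPS_{B,r}$, where $B$ is a finite-dimensional analytic Jacobi algebra with one vertex and $r\leq|\gamma|$. If $\gamma$ is not supported at a single vertex, then $r<|\gamma|$.
\end{corollary}
\begin{proof}
By Proposition \ref{key}, the sheaf $\phim{\Tr(W)}\IC'$ has finite support. By Lemma \ref{local}, its cohomology is a direct sum of objects $\BPS_{B,d}$, where $B$ is finite-dimensional with symmetric quiver and $|d|\leq|\gamma|$. If $\gamma$ is not supported at one vertex, every stable object of $\mathcal{W}$ has dimension at least two, so $|d|<|\gamma|$.

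If $d$ is supported at one vertex, we delete the other vertices, which replaces $B$ by a quotient. Otherwise we choose an attractor parameter $\theta'$ for $d$ and repeat the argument with $\BPS^{\theta'}_{B,d}\cong\BPS_{B,d}$. The total dimension drops at each repetition.
\end{proof}

\section{Jacobi algebras with one vertex}\label{onesec}
In this section the quiver has one vertex. A potential without constant or linear terms is \emph{finite} if its completed Jacobi algebra $B$ is finite-dimensional. We then put $n_r=\dim\BPS_{B,r}$. We have $\BPS_{B,1}=V(W^{\mathrm{ab}})$, so $n_1$ is the Milnor number of the abelianisation. Two potentials are \emph{equivalent} if they are related by formal changes of variables and by adding or removing nondegenerate quadratic forms in extra variables. Equivalent finite potentials have the same BPS cohomology.

\subsection{Obstructions to finiteness}
The first lemma follows the method of \cite{EG,IS}.

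\begin{lemma}\label{GS}
Give the variables $x_1,\dots,x_g$, where $g\geq3$, positive weights with $w_1+w_2+w_3=d$ and $w_i=d/2$ for $i>3$. If every term of $W$ has weight at least $d$, then $W$ is not finite. In particular, the Hessian of a finite potential has corank at most two.
\end{lemma}
\begin{proof}
Let $W_0=x_1x_2x_3-x_1x_3x_2+\sum_{i>3}x_i^2$. Its Ginzburg dg algebra resolves $\CC[x_1,x_2,x_3]$ \cite{Gi}. Give the generators of this dg algebra the weights $w_i$, $d-w_i$ and $d$, and divide by the span of words of weight greater than $n$. The potentials $W_0+\tau W$ define a family of differentials on this finite-dimensional graded space.

At $\tau=0$ the cohomology lies in degree zero. The same then holds for general $\tau$, with the same dimension. Rescale the potential and let $\tau\to\infty$. By semicontinuity, the completed Jacobi algebra of $W$ has dimension at least $\dim\CC[x_1,x_2,x_3]_{\leq n}$, for every $n$. For the last assertion, give the weight $d/3$ to three variables absent from the quadratic part.
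\end{proof}

\begin{lemma}\label{nearby}
Let $W_t$ be a polynomial family of potentials in $x,y$, with $W_0$ finite. There is a $\delta>0$ with the following property for all small $t$. Suppose that the simple $\CC(Q,W_t)$-modules $N_1,\dots,N_k$ admit norms with $\|x\|,\|y\|<\delta$. Then the local algebra at $N_1,\dots,N_k$ is finite-dimensional.
\end{lemma}
\begin{proof}
For some $n$, each word of length $n$ is congruent to a finite combination of longer words, modulo the relations of $W_0$. Modulo the relations of $W_t$ the same holds up to terms with coefficients $O(t)$.

After rescaling extension classes, any iterated extension $N$ of the $N_a$ has a norm with $\|x\|,\|y\|<\delta$. Let $E\subset\mathrm{End}_\CC(N)$ be spanned by the words of length less than $n$. Put $\mu=\sup_u\delta^{-|u|}\mathrm{dist}(u,E)\leq1$, where $u$ runs over all words. The congruences give $\mu\leq C(\delta+|t|\delta^{-n})\mu$, with $C$ independent of $N$ and of $\delta\leq1$. Choosing first $\delta$ and then $t$ small forces $\mu=0$. So the Loewy length of $N$ is bounded, and we conclude by Lemma \ref{local}(1).
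\end{proof}

\begin{lemma}\label{exclude}
A potential $x^{k+1}+U(x,y)$ is not finite in any of the following cases:
\begin{enumerate}
\item $k=2$, and each term of $U$ has degree at least $4$ in $y$;
\item $k=3$, and each term of $U$ has degree at least $3$ in $y$;
\item $k=2$, and each term of $U$ has length at least $5$ and degree at least $3$ in $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that it is finite. After truncating, we may assume that $U$ is a polynomial. Perturb $x^{k+1}$ by a small linear term, to a polynomial $P$ with distinct critical points $\lambda_1,\dots,\lambda_k$. By Lemma \ref{nearby}, the local algebra at the one-dimensional modules $(x,y)=(\lambda_a,0)$ is finite-dimensional. Its quiver has loops $x_a$ and arrows $y_{ab}$ for all $a,b$. Up to a constant, its potential is the trace of $P+U$ evaluated on the matrices $\mathrm{diag}(\lambda_a+x_a)$ and $(y_{ab})$.

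Now set $y_{1b}=1$ for $b\neq1$, and regard the remaining arrows as loops at a single vertex. The resulting potential $W'$ has no linear terms. It is the local potential at the module of dimension $(1,\dots,1)$ on which only these $y_{1b}$ are nonzero. This module is stable for an open cone of parameters. As the quiver is symmetric, a general one is an attractor parameter satisfying \eqref{sign}. So $W'$ is finite by Proposition \ref{key}.

In case (1), give $y_{11},y_{22}$ weight $1$ and $y_{21},x_1,x_2$ weight $2$. Every term of $W'$ has weight at least $4$, contradicting Lemma \ref{GS}.

In case (2) there are ten variables. Apart from the $x_a^2$, each quadratic term of $W'$ involves $y_{21}$ or $y_{31}$. The Hessian has rank at most seven, again contradicting Lemma \ref{GS}.

In case (3), write $\lambda_{1,2}=\pm\epsilon$. Apart from the $x_a^2$, the quadratic terms are $y_{11}y_{21}$ and $y_{22}y_{21}$, with coefficients $O(\epsilon^2)$, and $y_{21}^2$, with coefficient $O(\epsilon)$. The words $y^3$, $xy^3$ and $y^4$ would contribute
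\[
3(y_{11}+y_{22})y_{21},\qquad\epsilon(y_{11}-y_{22})y_{21},\qquad2y_{21}^2 .
\]
Including these words in the perturbation, with suitable coefficients $O(\epsilon)$, cancels the three quadratic terms. The Hessian then has corank three, a contradiction.
\end{proof}

\subsection{Normal forms}\label{nfsec}
Put $C=\left(\begin{smallmatrix}0&x\\1&y\end{smallmatrix}\right)$, and write $\tr$ for the sum of the diagonal entries of a matrix over $\CC\langle x,y\rangle$. We consider five systems of square matrices $X_i$, of sizes $k_i$, with exponents $p_i$:
\[
\begin{array}{c|c|c|c}
\text{type}&(X_i)&(p_i)&\kappa=\sum k_i^2/p_i-1\\\hline
\mathrm{I}&(x,\,y,\,-x-y)&(2,2,2)&1/2\\
\mathrm{II}&(x,\,y,\,-x-y)&(2,3,3)&1/6\\
\mathrm{III}&(x,\,y,\,-x-y)&(2,3,4)&1/12\\
\mathrm{IV}&(x,\,y,\,-x-y)&(2,3,5)&1/30\\
\mathrm{V}&(-y,\,C)&(4,5)&1/20
\end{array}
\]
In each case $\sum\tr X_i=0$ and $\sum k_i=3$. We give $x$ and $y$ weight one, except that $x$ has weight two in type V. Let $m$ be the last, and largest, exponent.

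\begin{lemma}\label{inter}
Let $M,N$ be $\CC\langle x,y\rangle$-modules, possibly infinite-dimensional, and let $\varphi_i\colon N^{k_i}\to M^{k_i}$ intertwine $X_i$. Suppose that the coefficients of $dx$ and $dy$ in $\sum\tr(\varphi_i\,dX_i)$ vanish. Then $\varphi_i=\varphi\cdot\mathrm{Id}$ for a single module homomorphism $\varphi$.
\end{lemma}
\begin{proof}
In types I--IV the hypothesis says that $\varphi_1=\varphi_2=\varphi_3$. In type V it says that the second row of $\varphi_2$ is $(0,\varphi_1)$. The first column of $C\varphi_2=\varphi_2C$ then gives $\varphi_2=\varphi_1\cdot\mathrm{Id}$. The second column says that $\varphi_1$ intertwines $x$ and $y$.
\end{proof}

In particular, the Jacobi relations of $\sum\tr P_i(X_i)$ say that
\begin{equation}\label{rel}
P_i'(X_i)=s\cdot\mathrm{Id}\quad\text{for all }i,\text{ for a central element }s.
\end{equation}

\begin{lemma}\label{traces}
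Let $\Lambda$ be the quotient of $\CC\langle x,y\rangle$ by the entries of the matrices $X_i^{p_i}$. Then $\Lambda/[\Lambda,\Lambda]$ is spanned by the elements $\tr X_i^j$ with $j\geq0$.
\end{lemma}
\begin{proof}
The algebras of types I--III are quotients of that of type IV. The latter is $e\Pi e$, where $\Pi$ is the preprojective algebra of $E_8$ and $e$ is the trivalent vertex, with $X_i$ the shortest loop into the $i$th leg \cite{ER}. Let $\tau$ be a trace on $e\Pi e$ that kills all $X_i^j$. Extend it to cycles in the doubled quiver, by zero on those that avoid $e$. A cycle at $e$ confined to the $i$th leg is a multiple of a power of $X_i$, so the extension respects all the preprojective relations. It is thus a trace on $\Pi$ that kills the vertex idempotents. These span $\Pi/[\Pi,\Pi]$ \cite{EE}, so $\tau=0$.

In type V, the second row of $C^5$ consists of the sums of all words of weights $4$ and $5$. The relations are therefore
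\[
y^4=0,\qquad x^2=-(xy^2+yxy+y^2x),\qquad xyx=yxy^2+y^2xy .
\]
We work modulo words of lower degree in $x$, so that $x^2=xyx=0$. Comparing $x(xyx)$ with $(x^2)yx$ gives the further relation
\[
\rho:=yxy^2x+xy^3x+xy^2xy=0 .
\]
Modulo commutators, $\rho y$, $\rho y^2$ and $\rho y^3$ are $2(xy^2)^2$, $3xy^2xy^3$ and $(xy^3)^2$. This removes the cyclic words of degree two in $x$.

Write $[ab]=xy^axy^bx$. Multiplying $\rho$ on the left by $xy$, $xy^2$ and $xy^3$ gives
\[
[22]=0,\qquad[32]=-[23],\qquad[33]=-[32]y .
\]
Hence $[23]y^2x=-[32]y^2x=-xy^3[22]=0$, and $[23]y^3x=xy^2[33]=-[23]y^2xy=0$. So all words of degree at least four in $x$ vanish. In degree three, $[23]y^2$ is a rotation of $[22]y^3=0$, and $[23]y^3$ is a rotation of its negative $[32]y^3$.

Only the words $y^j$ and $xy^j$ with $j\leq3$ remain. Modulo the exact relations, commutators and powers of $y$, the traces of $C^2,C^3,C^4,C^5$ are $2x$, $3xy$, $-2xy^2$, $-10xy^3$.
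\end{proof}

\begin{lemma}\label{tails}
Suppose that $W=\sum c_i\tr X_i^{p_i+1}+U$, where all $c_i\neq0$ and the terms of $U$ have weight at least $m+2$. Then $W$ is equivalent to $\sum\tr P_i(X_i)$, for power series $P_i$ of order exactly $p_i+1$.
\end{lemma}
\begin{proof}
Replace the entry $-x-y$, or $-y$ in type V, by a new variable of weight one. Add a variable $s$ of weight $m$, and the term $-s\sum\tr X_i$. After shifting $s$, this amounts to adding a nondegenerate quadratic form, so it is an equivalence.

Let $I$ be the homogeneous ideal generated by:
\begin{itemize}
\item $\sum\tr X_i$;
\item for $p_i=m$, the derivatives of $\tr(c_iX_i^{m+1}-sX_i)$ with respect to the variables in $X_i$;
\item for $p_i<m$, the elements $X_i^{p_i}$ and $[s,X_i]$.
\end{itemize}
Any element of $I$ of weight $n\geq m+2$ can be added to the potential by a change of variables, at the cost of terms of weight greater than $n$. For the first two kinds of generator, we shift the relevant variable by an element of higher weight. For $X_i^{p_i}\xi$, we shift $X_i$ by a multiple of $\xi$, and the errors have weights at least $\min(2n-p_i-1,\ n+m-p_i)>n$. For $[s,X_i]\zeta$, we conjugate $X_i$ by $1\pm\zeta$, which fixes the cyclic word $X_i^{p_i+1}$.

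Modulo $I$, the element $s$ is central, and $s\cdot\mathrm{Id}$ is a nonzero multiple of the $m$th power of the last matrix; in type V this is the calculation in Lemma \ref{inter}. The quotient by $I$ and $s$ is $\Lambda$. By Lemma \ref{traces} and induction on weight, cyclic words are spanned modulo $I$ by the elements $s^k\tr X_i^j$. We can therefore arrange, successively in each weight, that $U$ consists of traces of powers of the last matrix, together with words $s^kX_i^j$ with $j\geq1$ for the other $X_i$.

Each of these other $X_i$ is a single variable. Its part of the potential is $-sX_i$ plus terms of length at least three in $s$ and $X_i$. Substitutions $X_i\mapsto X_i+\xi(s,X_i)$, with $\xi$ of increasing length at least two, remove all the other terms of this part that contain $s$. They do not change its order at $s=0$. We reach $\sum\tr P_i(X_i)-s\sum\tr X_i$, and undo the first step.
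\end{proof}

\begin{proposition}\label{normal}
Let $W$ be a finite potential whose Hessian has corank two. Then $W$ is equivalent to $\sum\tr P_i(X_i)$ for one of the five types, with $P_i$ a polynomial of order $p_i+1$. The singularity $W^{\mathrm{ab}}$ is $D_n$ in type $\mathrm{I}$, is $E_6$ or $E_7$ in types $\mathrm{II}$--$\mathrm{IV}$, and is $E_8$ in type $\mathrm{V}$.
\end{proposition}
\begin{proof}
After splitting off the quadratic part \cite{BW1}, $W$ is a potential of order at least three in $x,y$. It suffices to reach the form in Lemma \ref{tails} and then truncate the $P_i$. In each case, the type of $W^{\mathrm{ab}}$ is read off from the leading terms by the recognition of simple singularities \cite{AGV}.

The cubic part of $W$ is nonzero, by Lemma \ref{GS} applied to $W+z^2$ with weights $(1,1,2)$. Cubic potentials in two variables are the same as binary cubics. If this cubic is not a cube, then in suitable coordinates it is $x^3+y^3+(-x-y)^3$ or $(x+y)^3+(x-y)^3+\frac14(-2x)^3$. Both are of type I.

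Assume now that the cubic part is $x^3$. By shifting $x$, terms of length $n\geq4$ containing $x^2$ can be added or removed at the cost of longer terms. Write the quartic part modulo these as $m_0y^4+4m_1xy^3+2m_2xyxy$. For $(y+\lambda x)^4$ we have $(m_0,m_1,m_2)=(1,\lambda,\lambda^2)$.

\emph{Case $m_0m_2\neq m_1^2$.} Diagonalising the matrix $(m_{i+j})$ in a general orthogonal basis writes the quartic part as $c(y+\lambda x)^4+c'(y+\lambda'x)^4$, with $cc'\neq0$ and $\lambda\neq\lambda'$. This is type II.

\emph{Case $m_0m_2=m_1^2$ and $m_0\neq0$.} We may take the quartic part to be $y^4$. Terms of length at least five containing $y^3$ can now also be added or removed. So $W=x^3+y^4+U$, where $U$ consists of cyclic words in $xy$ and $xy^2$ of length at least five. Modulo $x^2$ and $y^3$,
\[
(x+y)^5\equiv5xyxy^2,\qquad(\lambda x+y)^6\equiv2\lambda^3(xy)^3+3\lambda^2(xy^2)^2 ,
\]
and these three are the only such words of length five or six. If $xyxy^2$ occurs, we get type III. Otherwise $(xy)^3$ occurs by Lemma \ref{exclude}(1), and $(xy^2)^2$ occurs by Lemma \ref{exclude}(2) with $x$ and $y$ exchanged. We get type IV.

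\emph{Case $m_0=m_1=0$.} Remove all the terms containing $x^2$, other than $x^3$. By Lemma \ref{exclude}(3), $m_2\neq0$. By Lemma \ref{GS}, applied to $W+z^2$ with weights $(2,1,3)$, the term $y^5$ occurs. For these weights, shifting $y$ changes the coefficients of $xy^4$ and $y^6$ arbitrarily, at the cost of terms of weight at least seven. On the other hand,
\[
\tfrac12\tr C^6=x^3+3x^2y^2+\tfrac32xyxy+3xy^4+\tfrac12y^6
\]
becomes $x^3+\frac32xyxy$ plus multiples of $xy^4$ and $y^6$ after the substitution $x\mapsto x-y^2$. Rescaling $y$ gives type V.
\end{proof}

\subsection{Bounds on numerical invariants}\label{countsec}
\begin{proposition}\label{count}
For a finite potential as in Proposition \ref{normal}, we have $n_r\leq4$ for all $r\geq3$. In type $\mathrm{I}$ these numbers vanish. In type $\mathrm{V}$ we also have $n_2\leq6$.
\end{proposition}
\begin{proof}
Fix $r$. Add to each $P_i$ a small polynomial of degree at most $p_i$, and write $t$ for the coefficients. Let $R_i$ be the multiset of the $p_i$ small roots of $P_{i,t}'-s$. The map sending $(t,s)$ to the elementary symmetric functions of the $R_i$ is a submersion at the origin.

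Consider a simple module $N$ of the perturbed Jacobi algebra, close to the origin, with $\dim N\leq r$. By \eqref{rel}, $s$ acts by a scalar and the eigenvalues of $X_i$ lie in $R_i$. The identity $\sum\Tr X_i=0$ says that a linear form $\alpha$ in the roots vanishes, whose coefficients are the multiplicities of the eigenvalues.

Only finitely many forms can arise. Add to them the differences of roots within each $R_i$. The vanishing of two non-proportional forms from this list has codimension two in $(t,s)$, so it does not occur for general $t$. Thus for general $t$ the roots at such an $s$ are distinct, and simple modules with the same $s$ have proportional forms $\alpha$. By Sard's theorem we may also assume that $s$ is a simple zero of $\alpha$.

For two such modules with the same $s$, consider the restriction map
\[
\Ext^1_{\CC\langle x,y\rangle}(N,N')\to\bigoplus_i\Ext^1_{\CC[X_i]}(N^{k_i},N'^{k_i}).
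\]
By Lemma \ref{inter}, its cokernel is dual to $\Hom(N',N)$. Writing $E(N,N')$ for its kernel, we obtain
\begin{equation}\label{rigid}
\hom(N,N')+\hom(N',N)-\dim E(N,N')=\alpha\cdot\alpha'-\dim N\dim N'=:(\alpha,\alpha'),
\end{equation}
where the dot is the scalar product of the multiplicity vectors. By Cauchy--Schwarz, $(\alpha,\alpha)\geq\kappa(\dim N)^2>0$. Since $\alpha'$ is a positive multiple of $\alpha$, equation \eqref{rigid} forces $N\cong N'$. Since $\sum k_i=3$, the integer $(\alpha,\alpha)$ is even. Hence $(\alpha,\alpha)=2$ and $E(N,N)=0$.

On a self-extension of $N$, viewed as a free $\CC[\epsilon]/(\epsilon^2)$-module, the central element acts by a scalar $s+\epsilon s_1$. The trace identity gives $s_1\,d\alpha/ds=0$, so $s_1=0$. The $X_i$ are then semisimple, so the extension lies in $E(N,N)$ and splits. Modules with different $s$ have no extensions either. All local algebras at these modules are therefore semisimple. By Lemma \ref{family}(1), Lemma \ref{local} and \eqref{old}, $n_r$ is at most the number of such simple modules of dimension $r$.

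Write $k_ir=a_ip_i+b_i$ with $0\leq b_i<p_i$. The value $(\alpha,\alpha)=2$ is the least possible, so the multiplicities for $X_i$ are as equal as possible: $b_i$ of them are $a_i+1$ and the rest are $a_i$. Thus
\[
\kappa r^2+\sum_ib_i(p_i-b_i)/p_i=2 .
\]
This forces $r\leq2,3,4,6,5$ in types I--V respectively. The product $\Delta_r$ of the $\prod\binom{p_i}{b_i}$ possible forms $\alpha$ is holomorphic in $(t,s)$. As there is at most one simple module for each $s$, Rouch\'e's theorem gives $n_r\leq\mathrm{ord}_{s=0}\Delta_r(0,s)$.

At $t=0$, the elements of $R_i$ have as leading terms the $p_i$th roots of a nonzero multiple of $s$, and their sum is $O(s)$. In each case in the table below, there is a unique $j$ for which $p_j$ is largest subject to $b_j\neq0$. Moreover $p_j$ is prime or $b_j\in\{1,p_j-1\}$, so no $b_j$ distinct $p_j$th roots of unity sum to zero. Every factor of $\Delta_r$ therefore has order $1/p_j$. The resulting bounds $p_j^{-1}\prod\binom{p_i}{b_i}$ are
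\[
\begin{array}{c|ccccc}
r&2&3&4&5&6\\\hline
\mathrm{II}&&1\\
\mathrm{III}&&2&1\\
\mathrm{IV}&&4&3&2&1\\
\mathrm{V}&6&4&2&1
\end{array}
\]
and the proposition follows.
\end{proof}

\subsection{The BPS cohomology}
\begin{theorem}\label{onevertex}
If $B$ is a finite-dimensional analytic Jacobi algebra with one vertex, then $\BPS_{B,r}$ is of simple type for every $r$.
\end{theorem}
\begin{proof}
If the Hessian has corank at most one, then $W$ is equivalent to some $x^{n+1}$. In this case $\BPS_{B,1}=V(x^{n+1})$, and the other invariants vanish by \eqref{old}. By Lemma \ref{GS}, we may therefore assume that $W$ is as in Proposition \ref{normal}, which settles $r=1$.

Next let $r=2$, in types I--IV. The space $\Msp_2$ is $\mathbb{A}^5$, with coordinates $t_i=\Tr X_i$ and $d_i=\det X_i$ subject to $t_1+t_2+t_3=0$. So $\BPS_{B,2}=V(f)$ for the isolated singularity $f=\sum\Tr P_i(X_i)$. For a $2\times2$ matrix,
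\begin{align*}
\Tr X^3&=t^3-3td,&\Tr X^4&=t^4-4t^2d+2d^2,\\
\Tr X^5&=t^5-5t^3d+5td^2,&\Tr X^6&=t^6-6t^4d+9t^2d^2-2d^3 .
\end{align*}
The Hessian of $f$ is nondegenerate on $d_3=0$ in type I, and on $t_2=0$ in type II. In these cases $f$ is an $A_n$ singularity. In types III and IV, give $t_1,d_1,d_2$ weight $\frac12$ and $t_2$ weight $\frac14$, and give $d_3$ weight $\frac38$ or $\frac13$ respectively. Then $f$ is semi-quasi-homogeneous, with principal part stably equivalent to $t_2^4+t_2d_3^2$ or $t_2^4+d_3^3$. So $f$ is $D_5$ or $E_6$.

In all remaining cases $n_r<n_1$, by Propositions \ref{normal} and \ref{count}. We argue by lexicographic induction on $(r,n_1)$, over all $B$, and may assume that $n_r>0$. Choose $n_1-1$ words $w_j$ which, together with $1$, give a basis of the Milnor algebra of $W^{\mathrm{ab}}$. Put $W_t=W+\sum t_jw_j$. A simple singularity has modality zero \cite{AGV}. So for small $t\neq0$, every critical point of $W_t^{\mathrm{ab}}$ near the origin has Milnor number less than $n_1$.

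Form $V_t$ for the family $\Tr(W_t)$ on $\Msp_r$, with $t\neq0$ small. A point contributing to $V_t$ is a semisimple module $\bigoplus N_a^{d_a}$ near the origin, so it is represented by small matrices. By Lemmas \ref{local} and \ref{nearby}, it contributes $\BPS_{B',d}$, where $B'$ is finite-dimensional with symmetric quiver. Unless the point is $N^{\oplus r}$ with $\dim N=1$, Corollary \ref{reduce} writes this as a sum of BPS cohomologies of one-vertex algebras in dimensions less than $r$. In the exceptional case, $B'$ has one vertex and a smaller $n_1$.

By induction, $V_t$ is of simple type. The family has $n_1-1\geq n_r$ parameters, so Lemma \ref{family}(2) shows that $V_0=\BPS_{B,r}$ is of simple type.
\end{proof}

\section{Purity, positivity and monodromy}\label{finalsec}
We return to an arbitrary quiver. By Corollary \ref{reduce} and Theorem \ref{onevertex}, the BPS cohomology at attractor parameters is of simple type. This is the first assertion of Theorem \ref{ThmB}.

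\subsection{Proof of Theorem \ref{ThmA}}
Let $\mathcal{P}$ be the class of graded objects that are bounded below, and whose part in each degree $j$ is a summand of a finite sum of objects \eqref{blocks}. Objects of $\mathcal{P}$ are pure. The class is closed under finite sums, summands, tensor products and twists by $\LL^{\pm1/2}$, and hence under symmetric powers.

We show that $\HH_\gamma\in\mathcal{P}$ by induction on $|\gamma|$. Apply \eqref{WC} with an attractor parameter $\theta$ for $\gamma$. In a term with $k\geq2$, each factor $\HH^\theta_{\alpha_i}$ is a summand of $\HH_{\alpha_i}$, so it lies in $\mathcal{P}$. The remaining term is $\HH^\theta_\gamma$. By \eqref{INT}, it is built from the objects $\BPS^\theta_{A,\alpha}$ with $\alpha\leq\gamma$ proportional to $\gamma$. These are of simple type, so $\HH_\gamma\in\mathcal{P}$.

For any generic $\theta$, the isomorphisms \eqref{WC} and \eqref{INT} show that $\BPS^\theta_{A,\gamma}\otimes\LL^{1/2}$ is a summand of $\HH_\gamma$. So the finite-dimensional object $\BPS^\theta_{A,\gamma}$ lies in $\mathcal{P}$. By purity, its weight polynomial is $\sum_jb_j(-q^{1/2})^j$, where the $b_j$ are its Betti numbers.\qed

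\subsection{Proof of Theorem \ref{ThmB}}
We use the description of scattering diagrams by their initial data from \cite{KS} and \cite[Sec.1.2]{GHKK}. Work in the completed quantum torus over $\QQ(\!(v)\!)$, with $x^\alpha x^\beta=v^{-\langle\alpha,\beta\rangle}x^{\alpha+\beta}$. For each $\theta$, a series $g$ with constant term one factors uniquely as $g^\theta_+g^\theta_0g^\theta_-$, according to the sign of $\theta$ on the nonconstant monomials.

Let $a_\gamma(g)$ be the coefficient of $x^\gamma$ in $\log g^\theta_0$, for $\theta=\langle-,\gamma\rangle$. It equals the coefficient of $x^\gamma$ in $g$ plus a function of lower coefficients. So the $a_\gamma(g)$ determine $g$, and they can be prescribed freely.

We can also compute $a_\gamma(g)$ using an attractor parameter $\theta$. Modulo monomials with exponent not at most $\gamma$, we have $g_0^{\langle-,\gamma\rangle}=h_+g^\theta_0h_-$. All three factors are supported on $\ker\langle-,\gamma\rangle$, and $\log h_\pm$ have no term $x^\gamma$. If $\alpha+\beta=\gamma$ with $\alpha$ in this kernel, then $\langle\alpha,\beta\rangle=0$. So the commutators in the Baker--Campbell--Hausdorff formula do not contribute to $x^\gamma$.

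Put
\[
\cZ=\sum_{\gamma,j}\dim\HO^j(\HH_\gamma)\,v^jx^\gamma,\qquad\mathbb{E}(x)=\prod_{j\geq0}(1+v^{2j+1}x),\qquad\log\mathbb{E}(x)=\sum_{n\geq1}c_nx^n .
\]
Attractor cohomology lies in degree zero. So for an attractor parameter $\theta$, Theorem \ref{DMthm} gives
\begin{equation}\label{initial}
a_\gamma(\cZ)=\sum_{n\alpha=\gamma}c_n\dim\BPS^\theta_{A,\alpha}.
\end{equation}
By induction, $\omega_\gamma$ is independent of $\theta$.

Let $(\gamma_k)_{k\in K}$ list each dimension vector $\gamma$ exactly $\omega_\gamma$ times. For a finite subset $L\subset K$, pull back $\langle-,-\rangle$ along the map $\pi\colon\ZZ^L\to\ZZ^{Q_0}$ with $\pi(e_k)=\gamma_k$. In the corresponding quantum torus, with generators $y_k$, let $\cC_L$ be the series with $a_{ne_k}=c_n$ and all other $a_d$ zero. The definitions give $a_\gamma(\pi g)=\sum_{\pi d=\gamma}a_d(g)$. So by \eqref{initial}, if $L$ contains all $k$ with $|\gamma_k|\leq n$, then $\pi(\cC_L)$ and $\cZ$ agree in degrees at most $n$.

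Adjoin commuting variables $z_k$, with $y_lz_k=v^{-2\delta_{kl}}z_ky_l$. The elements $y^d/(v-v^{-1})$ span a Lie algebra over the local ring of $\QQ[v]$ at $v=1$, whose completion contains each $\log\mathbb{E}(y_k)$ and hence $\log\cC_L$. Conjugation by $\cC_L$ therefore specialises at $v=1$.

The specialisation is the wall-crossing automorphism, from the positive to the negative chamber, of the cluster scattering diagram with principal coefficients. Indeed both are characterised by the incoming walls $(e_k^\perp,1+y_k)$ \cite[Thm.1.17, Thm.1.21]{GHKK}. This automorphism sends $z_k$ to a theta function $z_kF_{L,k}(y)$, and $F_{L,k}$ has nonnegative integer coefficients \cite[Thm.1.13, Thm.3.5, Prop.3.8]{GHKK}. Setting variables to zero amounts to shrinking $L$, so $F_{L,k}$ contains the terms $1+y_k$.

We claim that $F_{L,k}$ also contains the monomial
\begin{equation}\label{monomial}
y_k\prod_{l\in L'}y_l^{\langle\gamma_l,\gamma_k\rangle},\qquad L'=\{l\in L:\langle\gamma_l,\gamma_k\rangle>0\}.
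\end{equation}
We may assume that $L=L'\cup\{k\}$. If $d$ involves both $k$ and $L'$, then $\langle e_k,d\rangle<0$, and so $a_d(\cC_{L'}\mathbb{E}(y_k))=0$. Hence $\cC_L=\cC_{L'}\mathbb{E}(y_k)$. It follows that $F_{L,k}=1+y_k\prod_{l\in L'}F_{L',l}^{\langle\gamma_l,\gamma_k\rangle}$, which proves the claim.

Now add to $Q$ a vertex $\infty$, with one arrow to each old vertex. Compare the two versions of \eqref{WC} for $\theta=\pm e_\infty^*$, in dimension one at $\infty$. After cancelling the cohomology of $\mathrm{pt}/\CC^*$, we obtain
\[
\cZ\,x^{e_\infty}=\Bigl(\sum_\gamma N_\gamma(v)x^{\gamma+e_\infty}\Bigr)\cZ .
\]
Here $N_\gamma(v)$ is the Poincar\'e polynomial of the vanishing cycle cohomology on the noncommutative Hilbert scheme. The element $x^{e_\infty}$ has the same commutation relations with the $x^{\gamma_k}$ as $\prod z_k^{|\gamma_k|}$ has with the $y_k$. So for $L$ and $n$ as above,
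\begin{equation}\label{framed}
\sum_\gamma N_\gamma(1)x^\gamma=\prod_{k\in L}\pi(F_{L,k})^{|\gamma_k|}\qquad\text{in degrees at most }n.
\end{equation}

The relevant critical locus in the Hilbert scheme parametrises quotients of the module $\bar A$. It is empty for $|\gamma|>\dim\bar A$. For the dimension vector of $\bar A$ it is a single point with zero tangent space, so there $N_\gamma(1)=1$. The left side of \eqref{framed} is thus a polynomial of total degree exactly $\dim\bar A$.

On the right side there is no cancellation, and each $x^{\gamma_k}$ occurs. So $|\gamma_k|\leq\dim\bar A$ for all $k$, and $K$ is finite. Taking $L=K$, each $\pi(F_{K,k})$ is a polynomial, and
\begin{equation}\label{exact}
\dim\bar A=\sum_{k\in K}|\gamma_k|\deg\pi(F_{K,k}).
\end{equation}
Bounding each degree below by \eqref{monomial} gives \eqref{new}.

If $A$ is analytic, each $\omega_{e_i}$ is the Milnor number of a critical point, and so is positive. The second sum in \eqref{new} is then positive unless $Q$ is symmetric. For symmetric $Q$, the equality is \cite[Thm.3.8]{D1}.\qed

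\subsection{Proof of Theorem \ref{ThmC}}
We compose paths from left to right. The vertices of $Q$ are $0,1,2$ and $v_j$ for $j\in\ZZ/6$. Writing $\bar\jmath\in\{0,1\}$ for the parity of $j$, the arrows are
\[
s_0\colon0\to1,\quad s_1\colon1\to2,\quad b\colon0\to2,\quad t_j\colon v_j\to v_{j+1},\quad p_j\colon v_j\to\bar\jmath,\quad q_j\colon\bar\jmath+1\to v_j .
\]
Put $s_j=s_{\bar\jmath}$. Let $b_j$ be $b$ for even $j$, and the trivial path at $1$ for odd $j$. The thirteen cycles are the terms of
\[
W_0=\sum_j(p_js_jq_j-t_jp_{j+1}b_{j+1}q_j)+t_0t_1\cdots t_5 .
\]

Give $q_j$ weight $3$ for even $j$ and weight $2$ for odd $j$. Give weight $1$ to $s_1$ and to the odd $t_j$, and weight $0$ to the remaining arrows. A cycle with no $q_j$ is a power of $t_0\cdots t_5$. An odd $q_j$ must be followed by $t_j$, by $p_js_1$, or by $p_j$ and an even $q_k$. Hence every cycle has weight at least $3$, and listing the paths of weight zero shows that equality holds only for the thirteen cycles. These cycles are linearly independent in $\ZZ^{Q_1}$. So after rescaling arrows, any potential $W$ in which they all occur is $W_0$ plus terms of weight at least $4$.

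For finite-dimensionality it suffices, by passing to the associated graded algebra, to treat $A_0=\CC(Q,W_0)$. Its relations include
\[
p_js_j=t_jp_{j+1}b_{j+1},\quad s_jq_j=b_jq_{j-1}t_{j-1},\quad p_{j+1}b_{j+1}q_j=t_{j+1}\cdots t_{j+5},\quad\sum_{j\text{ even}}q_jp_j=\sum_{j\text{ odd}}q_jp_j=0 .
\]
Put $e=\sum e_{v_j}$, $t=\sum t_j$, and $m_r=\sum_jp_jb_jq_{j-1+2r}$ for $r\in\ZZ/3$. By the first relation, $eA_0e$ is spanned by the products of an $e_{v_j}$ with a word in $t,m_0,m_1,m_2$. By the first two, $t$ commutes with each $m_r$. The third says that $m_0=t^5=:z$. The last ones give $\sum_rm_rm_{n-r}=0$ for $n\in\ZZ/3$, that is,
\[
m_1m_2+m_2m_1=-z^2,\qquad m_2^2=-2zm_1,\qquad m_1^2=-2zm_2 .
\]
Thus $m_1^3=-2zm_1m_2=-2zm_2m_1$, and so $m_1^3=z^3$. Also $m_1^4=4z^2m_2^2=-8z^3m_1$. Hence $z^3m_1=0$ and $z^6=0$, so $t$ is nilpotent. Modulo $t$, the elements $m_1,m_2$ generate a quotient of an exterior algebra. Therefore $eA_0e$ is finite-dimensional. The full subquiver on $0,1,2$ is acyclic, so $A_0$ is finite-dimensional too.

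Let $\gamma=(1,\dots,1)$. Let $N$ be the nilpotent module of dimension $\gamma$ on which the arrows of weight zero act by $1$ and the others by $0$. Those arrows connect all the vertices, so $N$ is stable for an open cone of parameters. Choose a generic $\theta$ in this cone.

Near $N$, fix the gauge by $b=s_0=p_j=1$. Then $s_1$, the $q_j$ and the $u_j=s_j-t_j$ are coordinates on $\Msp^\theta_\gamma$ centred at $N$, and
\[
\Tr(W_0)=\sum_jq_ju_j+\prod_j(s_j-u_j).
\]
For even $j$, change the weights of $u_j$ and $q_j$ to $\epsilon$ and $3-\epsilon$, with $\epsilon>0$ small. Then $\Tr(W)$ is semi-quasi-homogeneous, with principal part $\sum_jq_ju_j+\prod_{j\text{ odd}}(s_1-u_j)$. After shifting the $q_j$, this is $\sum_jq_ju_j+s_1^3$. So $N$ is an isolated critical point of type $A_2$, and it contributes the direct summand $V(x^3)$ to $\BPS^\theta_{A,\gamma}$.\qed

\end{document}
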